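\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\ur}{\mathrm{ur}}
\newcommand{\Nloc}{N^{\mathrm{loc}}_{\square}}
\newcommand{\Jac}[2]{\left(\frac{#1}{#2}\right)}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\Pic}{Pic}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
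\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[The Hasse principle for diagonal quartic surfaces]{The Hasse principle for almost all diagonal quartic surfaces of square discriminant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that $100\%$ of the everywhere locally soluble surfaces $a_0X_0^4+a_1X_1^4+a_2X_2^4+a_3X_3^4=0$ with $a_0a_1a_2a_3$ a square, ordered by height, have a dense set of rational points. Swinnerton-Dyer's treatment of these K3 surfaces assumes Schinzel's hypothesis and the finiteness of Tate--Shafarevich groups. We construct locally soluble genus one fibres with $2$-Selmer group of order $8$ without any hypothesis. The $2$-converse theorem of a recent preprint of OpenAI then supplies the rational points.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
A variety over $\Q$ fails the \emph{Hasse principle} if it has points over every completion of $\Q$ but no rational point. Skorobogatov \cite{Sko} has conjectured that for K3 surfaces every such failure comes from the Brauer--Manin obstruction. The classical test case is the family of diagonal quartic surfaces
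\[
X_{\ba}:\ a_0X_0^4+a_1X_1^4+a_2X_2^4+a_3X_3^4=0 .
\]
Put $\theta_{\ba}:=a_0a_1a_2a_3$. Santens \cite{San} found an asymptotic formula for the number of these surfaces with $|a_m|\le T$ which have a Brauer--Manin obstruction, and showed that $O(T^2(\log T)^2)$ of them have $\theta_{\ba}$ a square. This leaves open whether the unobstructed surfaces have rational points.

If $\theta_{\ba}$ is a square then $X_{\ba}$ is fibred in curves of genus one. Swinnerton-Dyer \cite{SD00} used this fibration to show that the Brauer--Manin obstruction is the only one, provided that $\theta_{\ba}$ is not a fourth power and no $\pm a_ma_n$ with $m\ne n$ is a square. His proof, like the general theory in \cite{CSS,Wit}, assumes both the finiteness of Tate--Shafarevich groups and Schinzel's hypothesis.

The first assumption can now be replaced by the $2$-converse theorem of OpenAI \cite{OA}. Colliot-Th\'el\`ene and Skorobogatov \cite{CS} have deduced Hasse principles for certain Kummer surfaces, and for certain pencils whose singular fibres all lie over rational points. In the latter case the Green--Tao--Ziegler theorem takes the place of Schinzel's hypothesis. This does not reach the general $X_{\ba}$ with $\theta_{\ba}$ a square. Its singular fibres lie over three quadratic points, so one would need simultaneous prime values of three irreducible binary quadratic forms.

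In this paper we do without Schinzel's hypothesis, at the cost of a small set of exceptions. Let
\begin{align*}
N_{\square}(T)&:=\{\ba\in(\Z\setminus\{0\})^4: |a_m|\le T\text{ for all }m,\ \theta_{\ba}\in\Q^{\times2}\},\\
\Nloc(T)&:=\{\ba\in N_{\square}(T): X_{\ba}\text{ is everywhere locally soluble}\}.
\end{align*}
We say that $X_{\ba}(\Q)$ is \emph{dense} if it is Zariski dense in $X_{\ba}$ and dense in $X_{\ba}(\R)$.

\begin{theorem}\label{main}
For all $\varepsilon>0$ and all large $T$ we have
\begin{align}
\#\{\ba\in\Nloc(T): X_{\ba}(\Q)\text{ is not dense}\}&\ll_\varepsilon T^2(\log T)^{1+\varepsilon},\label{upper}\\
\#\Nloc(T)&\gg_\varepsilon T^2(\log T)^{\frac{21}{8}-\varepsilon}.\label{lower}
\end{align}
In particular, $100\%$ of the everywhere locally soluble diagonal quartic surfaces with $\theta_{\ba}$ a square have a rational point.
\end{theorem}

The bound \eqref{upper} covers all failures of the Hasse principle in this family, and it is smaller than the bound in \cite{San} for those caused by the Brauer group.

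Call a smooth curve of genus one over $\Q$ \emph{good} if it is an everywhere locally soluble $2$-covering of an elliptic curve $E$ with $E[2]\subset E(\Q)$ and $\#\Sel_2(E)=8$. We will deduce \eqref{upper} from the following statement.

\begin{theorem}\label{selmer}
For all but $O_\varepsilon(T^2(\log T)^{1+\varepsilon})$ of the $\ba\in\Nloc(T)$ the surface $X_{\ba}$ contains a good curve.
\end{theorem}

The preprint \cite{OA} is used once, to show that a good curve has infinitely many rational points. Finiteness of Tate--Shafarevich groups would do equally well at that step. Theorem~\ref{selmer} and \eqref{lower} depend on neither.

We record two further results, which use \cite{OA} in the same way. Skorobogatov and Sofos \cite{SS} proved Schinzel's hypothesis on average over the polynomials involved. Our method is different, and it works even when the three quadratic forms are held fixed.

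\begin{corollary}\label{fixed}
Let $b_0,\dots,b_3$ be squarefree integers whose product is a square, such that no $b_mb_n$ with $m\neq n$ is a square. For all but $O_{\mathbf b,\varepsilon}(U^4(\log U)^{-2+\varepsilon})$ tuples of positive integers $u_m\le U$, the surface $\sum_m b_mu_m^2X_m^4=0$ has a dense set of rational points as soon as it is everywhere locally soluble.
\end{corollary}

\begin{corollary}\label{picard}
Theorem~\ref{main} remains true if the condition $\theta_{\ba}\in\Q^{\times2}$ is replaced by $\operatorname{rk}\Pic X_{\ba}\geq2$.
\end{corollary}

We do not obtain the Hasse principle for any prescribed surface. Nor do we say anything about the surfaces of Picard rank one over $\Q$, which form the bulk of all diagonal quartics and have no genus one fibration over $\Q$.

\subsection{Structure}
Write $a_m=b_mu_m^2$ with $b_m$ squarefree. The surface $X_{\ba}$ covers a quadric which does not depend on the $u_m$, a fact that Santens uses to compare Brauer classes. It follows that all surfaces with the same $b_m$ are fibred over the same conic, with singular fibres over the same points. We describe this fibration in \S2.

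Swinnerton-Dyer fixes the surface and searches for a fibre. He needs Schinzel's hypothesis because each unplanned prime of bad reduction imposes local conditions and may enlarge the Selmer group. We choose the point of the conic first, allowing a bounded number of unplanned primes. In \S3 we show that, whatever these primes are, the fibre is good for some pattern of Legendre symbols of a bounded number of prime factors of the $u_m$. The key device is a reserve of primes at which the Jacobian has reduction type $I_8$. Such a prime has no effect on the $2$-Selmer group while the reduction is non-split, and it can be used to shrink this group by making the reduction split. The $u_m$ decide which case occurs. This also removes the parity problem.

The analytic tools are collected in \S4. In \S5 we construct many points of the conic whose patterns are nearly independent, and conclude that almost every surface matches one of them. Corollary~\ref{picard} is proved in \S6.

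Shrinking Selmer groups with auxiliary primes is an idea of Swinnerton-Dyer \cite{CSS,SD00}, and we use it in a form close to that of Mazur and Rubin \cite{MR}. Treating the Legendre symbols of twisting primes as free variables goes back at least to \cite{SD08}. The linked sums of \S4.3 follow Heath-Brown \cite{HB} and \cite{San}.

\subsection{An interpretation of the exponents}
Each of the six pairs of coefficients can share prime factors. Ignoring local solubility, this gives a factor $(\log T)^6$. At such a prime the base conic is soluble with probability $\frac12$ and the surface with probability $\frac7{16}$, whence $\frac{21}{8}=6\cdot\frac7{16}$. Our argument needs three of the $u_m$ to have some large prime factors. It thus misses the tuples in which two of them do not, which is a saving of two logarithms. Using only the conic condition for these tuples gives the exponent $6\cdot\frac12-2=1$. We do not claim that this is optimal.

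\subsection{Notation and conventions}
The indices $m,n$ run over $\{0,1,2,3\}$, and $(j,k,\ell)$ is always a cyclic permutation of $(1,2,3)$. Hilbert symbols take values in $\{\pm1\}$. We write $\omega$ for the number of distinct prime factors and $d_s$ for the $s$-fold divisor function. The parameter $T$ is large and
\[
L:=\log T,\qquad \lambda:=\log\log T,\qquad Y:=\exp(\lambda^4).
\]
For $N\in\N$ we let $N^\sharp$ be the product of the primes $p>Y$ dividing $N$. The standard bound for non-negative multiplicative functions \cite[Theorem III.3.5]{Ten} gives, for $0<\kappa\le1$ and $x\geq1$,
\begin{equation}\label{mean}
\sum_{N\le x}\kappa^{\omega(N^\sharp)}\ll x\Big(\frac{\log Y}{\log 2x}\Big)^{1-\kappa}.
\end{equation}

\section{Algebraic preliminaries}
\subsection{Selmer groups}
For a field $F$ of characteristic $0$ put
\[
\cH(F):=\{z\in(F^\times/F^{\times2})^3: z_1z_2z_3=1\}.
\]
On $\cH(\Q_v)$ we have the symmetric pairing $\langle z,z'\rangle_v:=(z_1,z_2')_v(z_2,z_1')_v$, which is invariant under permutations of the indices. Hilbert reciprocity gives $\prod_v\langle z,z'\rangle_v=1$ for $z,z'\in\cH(\Q)$.

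Let $p$ be odd. An element $z\in\cH(\Q_p)$ has a valuation vector $v_p(z)\in\F_2^3$, and it is \emph{unramified} if $v_p(z)=0$. Let $\cH_p^{\ur}$ be the group of unramified elements and let $\cH_p^j:=\{z:z_j=1\}$. These groups are isotropic of order $4$. If $z\in\cH_p^{\ur}$ and $z'\in\cH_p^j$ is ramified, then
\begin{equation}\label{pairing}
\langle z,z'\rangle_p=\Jac{z_j}{p}.
\end{equation}

\begin{lemma}\label{shrink}
Let $W_v\subset\cH(\Q_v)$ be isotropic subgroups, one for each place, and let $G$ be the group of $z\in\cH(\Q)$ lying in every $W_v$. Suppose that $W_p=\cH_p^{\ur}$ for an odd prime $p$, and define $G'$ in the same way with $W_p$ replaced by $\cH_p^j$. If $z_j$ is a non-square in $\Q_p$ for some $z\in G$, then
\[
G'=\{z'\in G: z'_j\text{ is a square in }\Q_p\}\subsetneq G .
\]
\end{lemma}
\begin{proof}
Let $z'\in G'$. Then $\langle z,z'\rangle_v=1$ for $v\ne p$, and hence also for $v=p$. By \eqref{pairing} the element $z'$ is unramified at $p$, so $z'\in G$. The rest is clear.
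\end{proof}

We recall the basic facts on $2$-descent, see \cite[Chapter X]{Sil} and \cite[\S1]{CSS}. Let $E$ be the elliptic curve $y^2=(x-e_1)(x-e_2)(x-e_3)$ over $F$. The Kummer map $E(F)/2E(F)\to\cH(F)$ is injective and sends a point with $y\ne0$ to $(x-e_1,x-e_2,x-e_3)$. Its image contains $\alpha$ if and only if the $2$-covering given by $x-e_j=\alpha_jw_j^2$, $j=1,2,3$, has an $F$-point. For $F=\Q_v$ we call the image $W_v$. It is isotropic, and each of its elements comes from a point with $y\neq0$. For odd $p$ it has order $4$, and it equals $\cH_p^{\ur}$ if the differences $e_j-e_k$ are units. The group $\Sel_2(E)$ consists of the elements of $\cH(\Q)$ lying in every $W_v$.

We quote two results.

\begin{theorem}[{\cite[Theorem 1.1]{OA}}]\label{converse}
Let $E/\Q$ be an elliptic curve with $E(\Q)[2]\ne0$ whose $2^\infty$-Selmer group has corank $0$ or $1$. Then the rank of $E(\Q)$ equals this corank and $\Sha(E)$ is finite.
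\end{theorem}

\begin{theorem}[{\cite[Theorem 1.1]{LMvL}}]\label{lmvl}
If $\theta_{\ba}$ is a square and $X_{\ba}$ has a rational point outside the coordinate planes and its $48$ lines, then $X_{\ba}(\Q)$ is dense.
\end{theorem}

\begin{corollary}\label{gooddense}
If $\theta_{\ba}$ is a square and $X_{\ba}$ contains a good curve $C$, then $X_{\ba}(\Q)$ is dense.
\end{corollary}
\begin{proof}
We argue as in \cite[Corollary 1.3]{CS}. The Jacobian $E$ of $C$ satisfies $\operatorname{rk}E(\Q)+\dim\Sha(E)[2]=1$, so Theorem~\ref{converse} shows that $\Sha(E)$ is finite. By the Cassels--Tate pairing $\dim\Sha(E)[2]$ is even, hence zero. Thus $C\cong E$ has infinitely many rational points. The coordinate planes cut out smooth curves of genus $3$ on $X_{\ba}$, so only finitely many of these points are excluded in Theorem~\ref{lmvl}.
\end{proof}

\subsection{The fibration}\label{fibration}
Assume that $\theta_{\ba}$ is a square, and write $a_m=b_mu_m^2$ with $b_m$ squarefree and $u_m\in\N$. Put
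\[
\gamma:=\frac{b_0}{\sqrt{b_0b_1b_2b_3}},\qquad c_j:=\gamma b_ju_0u_1u_2u_3,\qquad h_j:=-b_kb_\ell .
\]
Let $Z$ be the conic
\[
Z:\ b_1q_1^2+b_2q_2^2+b_3q_3^2=0
\]
and let $Z^\circ\subset Z$ be given by $q_1q_2q_3\ne0$. For a point $q$ of $Z^\circ$ define $C_q\subset\mathbb P^3$ by the three equations
\begin{equation}\label{fibre}
q_ku_\ell X_\ell^2-q_\ell u_kX_k^2=\gamma b_jq_ju_0X_0^2 .
\end{equation}
Since $\sum c_jq_j^2=0$ we can choose $e_1,e_2,e_3$ with $e_k-e_\ell=c_jq_j^2$. Define
\[
E_q:\ y^2=(x-e_1)(x-e_2)(x-e_3),\qquad \alpha_j:=q_kq_\ell u_ku_\ell .
\]
Multiplying \eqref{fibre} by $q_ju_1u_2u_3$ turns it into
\[
\alpha_\ell(u_\ell X_\ell)^2-\alpha_k(u_kX_k)^2=(e_k-e_\ell)X_0^2 .
\]
So $C_q$ is the $2$-covering of $E_q$ of class $\alpha=(\alpha_1,\alpha_2,\alpha_3)$. The Kummer images of the $2$-torsion points of $E_q$ do not depend on $q$. They are $\tau_0:=1$ and
\[
\tau_1:=(-c_2c_3,c_3,-c_2),\quad \tau_2:=(-c_3,-c_3c_1,c_1),\quad\tau_3:=(c_2,-c_1,-c_1c_2).
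\]
The groups $W_v$ and the local classes of $\alpha$ are unchanged if we scale $q$ or multiply the $u_m$ by squares of $\Q_v^\times$.

\begin{lemma}\label{geometry}
The curve $C_q$ lies on $X_{\ba}$ and projects to the conic
\begin{equation}\label{conic}
b_1q_1u_1X_1^2+b_2q_2u_2X_2^2+b_3q_3u_3X_3^2=0 .
\end{equation}
If $X_{\ba}(\Q_v)\ne\emptyset$ then $C_q(\Q_v)\neq\emptyset$ for some $q\in Z^\circ(\Q_v)$. In particular, $Z(\Q)\neq\emptyset$ if $X_{\ba}$ is everywhere locally soluble.
\end{lemma}
\begin{proof}
Put $\xi_m:=u_mX_m^2$, $\xi:=(\xi_1,\xi_2,\xi_3)$ and $B:=\operatorname{diag}(b_1,b_2,b_3)$. Then \eqref{fibre} reads
\begin{equation}\label{cross}
\gamma\xi_0Bq+\xi\times q=0 .
\end{equation}
As $\gamma^2b_1b_2b_3=b_0$, this linear system in $q$ has determinant
\[
\gamma\xi_0\sum_mb_m\xi_m^2=\gamma\xi_0\sum_ma_mX_m^4 .
\]
So the dense part $\xi_0\ne0$ of $C_q$ lies on $X_{\ba}$. Taking the scalar product of \eqref{cross} with $\xi$ gives \eqref{conic}. Note that $X_1,X_2,X_3$ have no common zero on $C_q$.

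Conversely, at a $\Q_v$-point of $X_{\ba}$ with $\xi_0\neq0$ the system \eqref{cross} has a solution $q\ne0$. The scalar product with $q$ shows that $q\in Z(\Q_v)$. The six points of $Z\setminus Z^\circ$ account for a proper closed subset of $X_{\ba}$. We can avoid it because $X_{\ba}(\Q_v)$ is Zariski dense. The last claim is the Hasse principle for conics.
\end{proof}

\section{Computations for the Selmer group}
\subsection{Local computations}
If $q\in\Z_p^3$ is a primitive point of $Z$, then at least two of its coordinates are units. Indeed, the minimum of the $v_p(b_jq_j^2)$ is at most $1$ and is attained twice.

\begin{lemma}\label{local}
Let $p\nmid2b_0b_1b_2b_3$ and let $q\in\Z_p^3$ be a primitive point of $Z^\circ$.
\begin{enumerate}
\item If $p\nmid u_0u_1u_2u_3q_1q_2q_3$ then $\alpha\in W_p=\cH_p^{\ur}$.
\item Suppose that $p\nmid q_1q_2q_3$, $v_p(u_0u_1u_2u_3)=1$ and $p\mid u_m$. Then $W_p=\{\tau_0,\tau_1,\tau_2,\tau_3\}$, these elements have distinct valuation vectors, and $\alpha\in W_p$ if and only if $\alpha=\tau_m$ in $\cH(\Q_p)$.
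\item Suppose that $p\mid q_j$ and $p\nmid u_0u_1u_2u_3$. Then $h_j$ and $-c_kc_\ell$ are squares in $\Q_p$. Moreover $W_p=\cH_p^j$ if $c_k$ is a square in $\Q_p$, and $W_p=\cH_p^{\ur}$ otherwise.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) is clear. In (2) all $c_j$ have valuation $1$, so the four vectors $v_p(\tau_n)$ are distinct. It remains to note that $\#W_p=4$ and $v_p(\alpha)=v_p(\tau_m)$.

For (3) take $j=1$. The first claim follows from the equation of $Z$. The difference $e_2-e_3$ has positive even valuation $2\nu$, and $e_3-e_1=c_2q_2^2$ is a unit. Let $(x,y)\in E_q(\Q_p)$ with $y\ne0$.

If $v_p(x-e_2)<2\nu$ then $(x-e_2)(x-e_3)$ is a square, and hence so is $x-e_1$. If $v_p(x-e_2)>0$ then $x-e_1$ is a unit in the square class of $c_2$. Thus if $c_2$ is a square we have $W_p\subset\cH_p^1$.

If $c_2$ is not a square, then $v_p(x-e_2)\le0$ or $v_p(x-e_2)\ge2\nu$. In the first case $x-e_1$ is a square, and $v_p(x-e_2)$ equals $0$ or $v_p(x-e_1)$. In the second case $x-e_1$ is a unit, and one of $x-e_2,x-e_3$ has valuation $2\nu$. In both cases two of the three valuations are even, so $W_p\subset\cH_p^{\ur}$. The inclusions are equalities because all of these groups have order $4$.
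\end{proof}

At the remaining primes we only need a neighbourhood of uniform size on which nothing changes.

\begin{lemma}\label{constant}
Let $p$ be any prime with $X_{\ba}(\Q_p)\ne\emptyset$. There is a primitive point $q^{(p)}\in\Z_p^3$ of $Z^\circ$ with the following property. Every point $q$ of $Z$ congruent modulo $p^9$ to a unit multiple of $q^{(p)}$ lies in $Z^\circ$, has the same group $W_p$ as $q^{(p)}$, and satisfies $C_q(\Q_p)\ne\emptyset$.
\end{lemma}
\begin{proof}
The group $1+p^3\Z_p$ consists of squares. We first claim that two points $q,q'$ of $Z^\circ$ with all $q'_j/q_j\in1+p^3\Z_p$ have the same $\alpha$ and the same $W_p$. This is clear for $\alpha$. Given $x$, let $e_i$ be a root nearest to $x$ and put $x':=x-e_i+e_i'$. Then $|e_i-e_j|_p\le|x-e_j|_p$, so
\[
x'-e_j'=(x-e_j)+(e_i'-e_j')-(e_i-e_j)\in(x-e_j)(1+p^3\Z_p)
\]
for all $j$. This proves the claim. It thus suffices to find a primitive $q$ with $C_q(\Q_p)\ne\emptyset$ and all $v_p(q_j)\le6$.

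Start with the $q$ given by Lemma~\ref{geometry} and suppose that $v_p(q_1)\ge7$, say. Then $q_2,q_3$ are units, and $Z^\circ$ has a point $q'=(q_1/p^2,q_2,q_3')$ with $q_3'/q_3\in1+p^3\Z_p$. It has the same $\alpha$. Writing $w=x-e_2$, we know that $\alpha$ is the class of
\[
(w-c_3q_3^2,\ w,\ w+c_1q_1^2)
\]
for some $w\in\Q_p$. We find a $w'$ which gives the same class for $q'$. If $v_p(w/c_3)\ge7$ take $w':=w/p^4$. The last two entries are divided by $p^4$, and the first stays in the class of $-c_3$. If $v_p(w/c_3)\le6$ take $w':=w(q_3'/q_3)^2$. The first two entries are multiplied by a square, and the third stays in the class of $w$ because $v_p(c_1q_1'^2/w')\ge10-1-6=3$. Hence $C_{q'}(\Q_p)\ne\emptyset$, and we repeat the process.
\end{proof}

At the real place $W_\infty$ does not depend on $q$, and $\alpha$ depends only on the signs of the $q_j$.

\subsection{Twisting tuples}\label{tuples}
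For the rest of this section fix the $b_m$, and assume that no $b_mb_n$ with $m\ne n$ is a square. Fix also $r\in\N$ and $u_0',\dots,u_3'\in\N$, and put $K:=r+3$. Let $\Sigma$ consist of $\infty$ and the primes dividing $30\prod_mb_mu_m'$.

\begin{definition}
A \emph{twisting tuple} is a tuple $\bP=(P_1,\dots,P_K,R_1,R_2)$ of distinct primes outside $\Sigma$. It defines a surface $X_{\ba}$ through
\[
u_0=u_0'P_1\cdots P_K,\qquad u_1=u_1'R_1,\qquad u_2=u_2'R_2,\qquad u_3=u_3' .
\]
Let $S\supset\Sigma$ be a finite set of places disjoint from $\bP$. The \emph{$S$-type} of $\bP$ consists of the classes of its members in $\Q_v^\times/\Q_v^{\times2}$ for $v\in S$, together with the Legendre symbols between its members. We say that $q\in Z^\circ(\Q)$ is \emph{good for} $\bP$ if the corresponding curve $C_q$ is good.
\end{definition}

\begin{lemma}\label{transport}
Let $\bP,\bP'$ have the same $S$-type. Substituting the members of $\bP'$ for those of $\bP$ gives an isomorphism $\sigma$ between the subgroups of $\cH(\Q)$ unramified outside $S\cup\bP$ and outside $S\cup\bP'$. It preserves the image in $\cH(\Q_v)$ for $v\in S$. At corresponding members of the tuples it preserves valuation vectors and local triviality.

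In particular, let $q\in\Z^3$ be a primitive point of $Z^\circ$ such that all primes dividing $q_1q_2q_3$ lie in $S$. If $q$ is good for $\bP$, then it is good for $\bP'$.
\end{lemma}
\begin{proof}
The first part is quadratic reciprocity. For the second, note that $\sigma$ carries $\alpha$ and the $\tau_m$ to their analogues for $\bP'$. For $v\in S$ the two groups $W_v$ agree. At the other places they are described by Lemma~\ref{local}(1) and (2). So $\sigma$ respects all local conditions.
\end{proof}

Fix a twisting tuple $\bP^0$ whose surface is everywhere locally soluble. Choose points $q^{(p)}$ as in Lemma~\ref{constant} for the primes $p\in\Sigma$, and choose signs for the $q_j$ which make $C_q(\R)$ non-empty. This fixes groups $W_v$ for $v\in\Sigma$. These choices remain valid for every tuple with the $\Sigma$-type of $\bP^0$.

A \emph{labelled set} is a finite set $\Lambda$ of primes outside $\Sigma$, each with a label $j\in\{1,2,3\}$. Let $\bP$ be disjoint from $\Lambda$ and have the $\Sigma$-type of $\bP^0$. Define $V_{\bP}(\Lambda)$ as the group of $z\in\cH(\Q)$ which lie
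\begin{itemize}
\item in $W_v$ for $v\in\Sigma$,
\item in $\{\tau_0,\dots,\tau_3\}$ at $R_1$ and $R_2$,
\item in $\cH_p^j$ at each $p\in\Lambda$ with label $j$,
\item in $\cH_p^{\ur}$ at all other primes, including $P_1,\dots,P_K$.
\end{itemize}
All of these local groups are isotropic.

\begin{lemma}\label{bulk}
Let $\mathcal P$ be a set of primes outside $\Sigma\cup\bP^0$ with at least $2\#\Sigma+4$ elements in each invertible class modulo $8R_1^0R_2^0\prod_{p\in\Sigma}p$. There is a labelled set $\Lambda\subset\mathcal P$ with $\#\Lambda\le2\#\Sigma+4$ and $V_{\bP^0}(\Lambda)=1$, such that each $p\in\Lambda$ with label $j$ satisfies $p\equiv3\pmod4$ and $\Jac{h_j}{p}=1$.
\end{lemma}
\begin{proof}
We have $\dim V_{\bP^0}(\emptyset)\le2\#\Sigma+4$. We add primes one at a time so that the group decreases strictly. Let $z\ne1$ lie in the current group, which is a subgroup of $V_{\bP^0}(\emptyset)$.

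Modulo squares we have $h_1h_2h_3=-1$, and $h_j\ne-1$ by assumption. We claim that $z_j\notin\{1,h_j\}$ for some $j$. If not, then since at least two entries of $z$ are non-trivial, the relation $z_1z_2z_3=1$ gives $h_1h_2h_3=1$ or $h_kh_\ell=1$ for some $k,\ell$. Both are impossible.

For this $j$ both $-1$ and $z_j$ are non-trivial modulo $h_j$ and squares. So there is an invertible residue class all of whose primes satisfy $\Jac{h_j}{p}=1$ and $\Jac{-1}{p}=\Jac{z_j}{p}=-1$. Add an unused prime of $\mathcal P$ from this class, with label $j$, and apply Lemma~\ref{shrink}.
\end{proof}

\subsection{Finding a good twist}
Let $\Lambda$ be as in Lemma~\ref{bulk}. Let $\Pi=\{\pi_1,\pi_2,\pi_3\}$ be a labelled set in which $\pi_j$ has label $j$, and let $\Theta$ be a labelled set with $2K$ primes of each label. Assume that $\Lambda,\Pi,\Theta$ are disjoint.

\begin{proposition}\label{core}
Let $q\in\Z^3$ be a primitive point of $Z^\circ$ with the following properties.
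\begin{enumerate}
\item It has the chosen signs, and for every prime $p\in\Sigma$ it is congruent modulo $p^9$ to a unit multiple of $q^{(p)}$.
\item If $p\in\Lambda$ has label $j$, then $p\mid q_j$ and $\alpha_j$, formed with $\bP^0$, is a square modulo $p$.
\item We have $v_{\pi_j}(q_j)=1$, and $v_p(q_j)=2$ if $p\in\Theta$ has label $j$.
\item The set $\Omega$ of primes outside $\Sigma\cup\Lambda\cup\Pi\cup\Theta$ dividing $q_1q_2q_3$ has at most $r$ elements.
\end{enumerate}
Put $\cN:=\Lambda\cup\Pi\cup\Theta\cup\Omega$. Then $q$ is good for some twisting tuple which is disjoint from $\cN$ and has the $\Sigma$-type of $\bP^0$.
\end{proposition}

Nothing is assumed about the primes in $\Omega$ apart from their number.

\begin{proof}
Give $p\in\Omega$ the label $j$ for which $p\mid q_j$. Start with a tuple $\bP$ which is disjoint from $\cN$ and has the $(\Sigma\cup\Lambda)$-type of $\bP^0$. By Dirichlet's theorem we can replace a member $P$ of the tuple so that any chosen symbols $\Jac{P}{p}$ with $p\in\cN$ change sign, while the rest of the $(\Sigma\cup\cN)$-type is kept. We call this \emph{reversing} these symbols. We will never reverse a symbol of $R_1$ or $R_2$ at $\Lambda$. The elements of $V_{\bP}(\Lambda)$ are unramified outside $\Sigma\cup\Lambda\cup\{R_1,R_2\}$, so substitution as in Lemma~\ref{transport} shows that throughout the proof
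\begin{equation}\label{Vtrivial}
V_{\bP}(\Lambda)=1 .
\end{equation}
For $p\in\cN$ with label $j$ put
\[
\rho_p:=\Jac{\alpha_j}{p},\qquad s_p:=\Jac{c_k}{p}.
\]

\emph{Step 1: local solubility.}
We will arrange that $C_q$ is everywhere locally soluble and that
\begin{equation}\label{signs}
\rho_p=1\text{ on }\cN,\qquad s_p=1\text{ on }\cN\setminus\Theta,\qquad s_p=-1\text{ on }\Theta .
\end{equation}
Each $\alpha_j$ involves $R_1$ or $R_2$ but not $P_1$, whereas each $c_k$ involves $P_1$. So by reversing symbols of $R_1,R_2$ at $\Theta\cup\Omega$, and then symbols of $P_1$, we obtain \eqref{signs} outside $\Pi$. By Lemma~\ref{local}(3) we then have $\alpha\in W_p$ for $p\in\cN\setminus\Pi$. For $p\in\Theta$ this uses that $\alpha$ is unramified at $p$.

Let $P$ be a member of the tuple. By Lemma~\ref{local}(2), the condition $\alpha\in W_P$ prescribes $\Jac{q_2q_3}{P}$ and $\Jac{q_1q_3}{P}$ in terms of the $\Sigma$-type. Since $v_{\pi_j}(q_j)=1$, exactly two choices for the three symbols $\Jac{P}{\pi_j}$ achieve this, and they are opposite. Make such a choice for each $P$. Now $C_q$ has points at all places outside $\Pi$, and we may still reverse the whole triple of symbols of any member.

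Reversing the triple of $R_2$ changes $\rho_{\pi_1}$ but not $\rho_{\pi_2}$. Reversing that of $R_1$ does the opposite. Reversing that of $P_1$ changes neither, but changes $s_{\pi_1}$. We can therefore arrange that
\[
\rho_{\pi_1}=\rho_{\pi_2}=s_{\pi_1}=1 .
\]

The other three signs follow from reciprocity. As $h_j$ is a square modulo $\pi_j$, the conic \eqref{conic} has a $\Q_{\pi_j}$-point if and only if $\rho_{\pi_j}=1$. It thus has points at all places other than $\pi_3$, and hence $\rho_{\pi_3}=1$. Now $\alpha$ is a ramified element of $\cH_{\pi_j}^j$ for each $j$. Isotropy gives $\langle\tau_1,\alpha\rangle_v=1$ for $v\notin\Pi$. So by \eqref{pairing} and Lemma~\ref{local}(3),
\[
1=\Jac{-c_2c_3}{\pi_1}\Jac{c_3}{\pi_2}\Jac{-c_2}{\pi_3}=s_{\pi_2}s_{\pi_3}.
\]
In the same way $\tau_2$ gives $s_{\pi_3}s_{\pi_1}=1$. This proves \eqref{signs}, and $C_q$ has points at the primes of $\Pi$ as well.

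\emph{Step 2: classes unramified at the $P_i$.}
Put $V:=V_{\bP}(\Lambda\cup\Pi\cup\Omega)$. By \eqref{signs} and Lemma~\ref{local}, this is the group of elements which are unramified at $P_1,\dots,P_K$ and lie in $W_v$ at all other places. In particular $\alpha\in V$.

Let $\epsilon_j\in\F_2^3$ have entry $0$ in position $j$ and $1$ elsewhere. For $z\in V$ and $p\in\Pi\cup\Omega$ with label $j$ we have $v_p(z)=n_p(z)\epsilon_j$ with $n_p(z)\in\F_2$. By \eqref{Vtrivial} the $n_p(z)$ determine $z$. Hence $\dim V/\langle\alpha\rangle\le r+2=K-1$.

We claim that for each $z\in V\setminus\langle\alpha\rangle$ there is a set $A\subset\Pi\cup\Omega$ with
\begin{equation}\label{setA}
\sum_{p\in A}v_p(\alpha)=0,\qquad\sum_{p\in A}v_p(z)\ne0 .
\end{equation}
We have $n_{\pi_j}(\alpha)=1$ for all $j$, and $\epsilon_1+\epsilon_2+\epsilon_3=0$ is the only relation between the $\epsilon_j$. So if the $n_{\pi_j}(z)$ are not all equal we can take $A=\Pi$. Otherwise we may replace $z$ by $\alpha z$ if necessary and assume that they all vanish. Then $n_p(z)=1$ for some $p\in\Omega$, with label $j$ say. Take $A=\{p\}$ if $n_p(\alpha)=0$, and $A=\{p,\pi_j\}$ otherwise. This proves the claim.

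Let $i<K$, and reverse the symbols of both $P_i$ and $P_K$ at the primes of such a set $A$. The classes of the $u_m$ at $\Sigma\cup\cN$ do not change, so \eqref{signs} and $V$ are preserved. By \eqref{setA} the class $\alpha$ remains trivial at $P_i$ and $P_K$, so $C_q$ remains everywhere locally soluble. If $z$ was trivial at $P_i$, then by \eqref{setA} it no longer is.

We treat $i=1,\dots,K-1$ in turn. If some $z\in V\setminus\langle\alpha\rangle$ is trivial at $P_1,\dots,P_{i-1}$, we make sure in this way that it is non-trivial at $P_i$. By the bound on the dimension, in the end only $1$ and $\alpha$ are trivial at all the $P_i$.

Let $\Sel^0\subset\Sel_2(E_q)$ be the subgroup defined by $v_{P_1}(z)=\dots=v_{P_K}(z)$. Any $z\in\Sel^0$ becomes unramified at all the $P_i$ after multiplication by some $\tau_m$. It then lies in $V$, and it is trivial at all the $P_i$ by Lemma~\ref{local}(2). Therefore
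\begin{equation}\label{sel0}
\Sel^0=\langle\alpha,\tau_1,\tau_2\rangle .
\end{equation}
The valuations at $P_1$ and $\pi_1$ show that this group has order $8$. Its codimension in $\Sel_2(E_q)$ is at most $2K-2$.

\emph{Step 3: the remaining classes.}
Suppose that $z\in\Sel_2(E_q)\setminus\Sel^0$. For some $j$ the set $I$ of those $i$ for which $v_{P_i}(z_j)$ is odd is a non-empty proper subset of $\{1,\dots,K\}$. Take $p\in\Theta$ with label $j$ and $s_p=-1$. Reverse the single symbol $\Jac{P_i}{p}$, where we choose $i\in I$ if $z_j$ is a square at $p$ and $i\notin I$ if it is not.

This changes $s_p$, so $W_p$ changes from $\cH_p^{\ur}$ to $\cH_p^j$. Apply Lemma~\ref{transport} with $S=(\Sigma\cup\cN)\setminus\{p\}$. The substitution $\sigma$ maps the old Selmer group onto the group $G$ defined by $\cH_p^{\ur}$ and the new groups $W_v$ for $v\ne p$. It preserves $\alpha$ and the $\tau_m$. By the choice of $i$, the entry $(\sigma z)_j$ is a non-square at $p$. Lemma~\ref{shrink} now shows that the new Selmer group is a proper subgroup of $G$. It contains $\alpha$, because $\rho_p=1$ still holds. So $C_q$ is still everywhere locally soluble, \eqref{sel0} is still true, and the Selmer group has become smaller.

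We can repeat this as long as necessary, since $\Theta$ has $2K$ primes of each label and at most $2K-2$ steps occur. In the end $\Sel_2(E_q)=\Sel^0$, and $q$ is good.
\end{proof}

\section{Analytic preliminaries}
\subsection{Almost prime points on conics}
The following lemma provides the points $q$ needed in Proposition~\ref{core}. It is essential that $r$ does not depend on the conic or on the congruence conditions.

\begin{lemma}\label{sieve}
There is an absolute constant $r\in\N$ with the following property. Suppose that $Z(\Q)\ne\emptyset$. Let $M$ be a squarefree number divisible by all primes dividing $30b_1b_2b_3$, and for $p\mid M$ let $q^{(p)}\in\Z_p^3$ be a primitive point of $Z$. Let $\cB$ be a finite set of primes and let $H\ge\max(M,\#\cB)$. Then $Z^\circ$ has a primitive point $q\in\Z^3$, with any prescribed signs, such that
\begin{enumerate}
\item $|q_j|\le H^r$ for all $j$,
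\item $q$ is congruent modulo $p^9$ to a unit multiple of $q^{(p)}$ for all $p\mid M$,
\item at most $r$ primes $p\nmid M$ divide $q_1q_2q_3$, and none of them lies in $\cB$.
\end{enumerate}
\end{lemma}
\begin{proof}
All implied constants in this proof are absolute. Replacing $H$ by a fixed power, we may assume that it is large. Write $w\cdot w':=\sum b_jw_jw'_j$. By \cite{Cas} there is a primitive $\mathbf w_0\in\Z^3$ of size $H^{O(1)}$ with $\mathbf w_0\cdot\mathbf w_0=0$. Complete it to a basis $\mathbf w_0,\mathbf w_1,\mathbf w_2$ of $\Z^3$ of size $H^{O(1)}$ and put
\[
\varphi(x,y):=(w\cdot w)\mathbf w_0-2(\mathbf w_0\cdot w)w,\qquad w=x\mathbf w_1+y\mathbf w_2 .
\]
This is the inverse of the projection from $\mathbf w_0$. It is an isomorphism $\mathbb P^1\to Z$ over $\Q$, and over $\F_p$ for all $p\nmid M$. So the determinant $\Delta$ of the three quadratic forms $\varphi_j$ is composed of primes dividing $M$. We have $|\Delta|\le H^{O(1)}$, and for coprime $x,y$ the greatest common divisor of the $\varphi_j(x,y)$ divides $\Delta$. The same holds over $\Z_p$.

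After a substitution $y\mapsto y+ix$ with $0\le i\le6$ we may assume that all $\varphi_j(1,0)$ are non-zero. Changing the signs of the $\varphi_j$, we may assume that these numbers have the prescribed signs.

For $p\mid M$ choose a primitive $(x_p,y_p)\in\Z_p^2$ mapping to $q^{(p)}$, and put $M':=M^9|\Delta|$. Choose $y_0\in\N$ congruent to each $y_p$ modulo $M'\Z_p$, and to $1$ modulo each prime $p\nmid M$ dividing $\prod_j\varphi_j(1,0)$. Then choose $x_0\in\N$ congruent to each $x_p$ modulo $M'\Z_p$, and to $1$ modulo each prime $p\nmid M$ dividing $y_0$. Both can be taken of size $H^{O(1)}$, and they are coprime. Put
\[
g:=\gcd_j\varphi_j(x_0,y_0),\qquad q(N):=g^{-1}\varphi(x_0+NM'y_0,\ y_0).
\]
The polynomials $q_j(N)$ have integer coefficients of size $H^{O(1)}$. For all $N\in\Z$ the vector $q(N)$ is primitive and satisfies (2). It has the prescribed signs once $N$ exceeds a fixed power of $H$.

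Let $f:=q_1q_2q_3$ and $p\nmid M$, so that $p\ge7$. If $p\mid y_0$ then $f$ has no root modulo $p$, and otherwise it has at most $6$. We may therefore apply the fundamental lemma of the sieve \cite[Fundamental Lemma 6.3]{IK} in dimension $6$. For a large absolute constant $s$, it gives $\gg H^s(\log H)^{-6}$ integers $N\in(H^s,2H^s]$ such that $f(N)$ has no prime factor $p<H^2$ with $p\nmid M$. Only $O(H^{s-1})$ of these have $f(N)$ divisible by a prime $p\ge H^2$ of $\cB$. Any other one gives the required point, because $|f(N)|\le H^{O(1)}$.
\end{proof}

From now on $r$ is this constant and $K=r+3$.

\subsection{Exceptional moduli}
Fix $D>0$ and put $Q:=T^{\lambda^2}$. Call an odd squarefree number $1<M\le Q$ \emph{$D$-exceptional} if there is a power of two $x\in[Y/2,T]$ such that
\[
\Big|\sum_{x<P\le2x}\Jac{P}{M}\Big|>xL^{-D},
\]
where $P$ runs over primes. We count these moduli by Linnik's device of applying the large sieve to a high power.

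\begin{lemma}\label{exceptional}
The number of primes dividing some $D$-exceptional modulus is $T^{o(1)}$.
\end{lemma}
\begin{proof}
Fix $x$ and put $s:=\lceil2\log Q/\log x\rceil\ll L/\lambda^2$. The $s$-th power of the sum has the form $\sum_{N\le(2x)^s}c(N)\Jac{N}{M}$ with $\sum c(N)^2\le s!\,x^s$. The characters are primitive, so by the large sieve \cite[Theorem 7.13]{IK}
\[
\sum_M\Big|\sum_{x<P\le2x}\Jac PM\Big|^{2s}\le\big(Q^2+(2x)^s\big)s!\,x^s\le2(2s)^sx^{2s}.
\]
Thus at most $2(2sL^{2D})^s=\exp(O_D(L/\lambda))$ moduli are exceptional for this $x$. There are $O(L)$ values of $x$, and each modulus has $O(L\lambda^2)$ prime factors.
\end{proof}

\subsection{Linked sums}
Let $\bt=(t_{mn})$ denote six positive integers with squarefree product, indexed by the two-element subsets of $\{0,1,2,3\}$. Put $t_j:=t_{0j}t_{k\ell}$. Call $\bt$ \emph{degenerate} if at most one of $t_1^\sharp,t_2^\sharp,t_3^\sharp$ exceeds $1$. Given signs $\sigma_1,\sigma_2,\sigma_3$, define
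\[
I(\bt):=\prod_{j=1}^3\prod_{p\mid t_j^\sharp}\Big(1+\Jac{\sigma_jt_kt_\ell}{p}\Big),\qquad I_0(\bt):=1+\prod_{j=1}^3\Jac{\sigma_jt_kt_\ell}{t_j^\sharp}.
\]

\begin{lemma}\label{linked}
Let $f_{mn}:\N\to[0,1]$ be supported on $[1,T_{mn}]$, where $1\le T_{mn}\le2T$. Then
\[
\sum_{\bt\text{ non-degenerate}}\big(I(\bt)-I_0(\bt)\big)\prod f_{mn}(t_{mn})\ll L^{18}Y^{-\frac1{32}}\prod T_{mn}.
\]
\end{lemma}
\begin{proof}
Expanding the product gives
\[
I(\bt)=\sum_{d_{mn}d'_{mn}=t_{mn}^\sharp}\ \prod_j\Jac{\sigma_jt_kt_\ell}{d_{0j}d_{k\ell}}.
\]
Call a term \emph{linked} if it has a variable $d>1$ and a variable $d'>1$ which divide different $t_j$. If $\bt$ is degenerate then no term is linked. Otherwise the only unlinked terms are the one with all $d_{mn}=1$ and the one with all $d'_{mn}=1$, and these add up to $I_0(\bt)$. So we must bound the sum of the linked terms over all $\bt$.

Write $t_{mn}=s_{mn}d_{mn}d'_{mn}$. Split the $18$ variables into dyadic ranges, with the value $1$ as a range of its own. In each of the $O(L^{18})$ boxes of linked terms choose $d,d'$ as above. Both exceed $Y$. Once the other variables are fixed, the summand has the form $\beta(d)\beta'(d')\Jac{d'}{d}$ with $|\beta|,|\beta'|\le1$. The symbol takes care of the coprimality of $d$ and $d'$. By \cite[Lemma 4]{HB}, such a sum over odd squarefree $d\in(x,2x]$ and $d'\in(x',2x']$ is $O(xx'\min(x,x')^{-1/32})$. Summing trivially over the other variables finishes the proof.
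\end{proof}

\section{Counting}
\subsection{Reductions}
Fix $A>0$.

\begin{lemma}\label{typical}
There is a constant $B=B(A)$ such that all but $O_A(T^2L^{-A})$ of the $\ba\in N_\square(T)$ satisfy
\begin{equation}\label{typ}
\omega(\theta_{\ba})\le B\lambda,\qquad v_p(\theta_{\ba})\le2\text{ for all }p>Y .
\end{equation}
\end{lemma}
\begin{proof}
For $N\le T^2$ at most $16d_4(N^2)\le16d_{10}(N)$ tuples have $\theta_{\ba}=N^2$. So the first condition fails for $\ll2^{-B\lambda}\sum_{N\le T^2}d_{20}(N)\ll2^{-B\lambda}T^2L^{19}$ tuples. The second fails for $\ll\sum_{p>Y}T^2L^9p^{-2}$ tuples.
\end{proof}

Under \eqref{typ}, a prime $p>Y$ dividing $u_m$ divides $\prod_nb_nu_n$ exactly once. Let $\cU$ be the set of positive integers up to $T$ which have fewer than $K$ prime factors larger than $Y$, counted with multiplicity. By Mertens' theorem
\begin{equation}\label{sumU}
\sum_{u\in\cU}\frac1u\ll\lambda^{K+4}.
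\end{equation}
Call $\ba$ \emph{flexible} if no $b_mb_n$ with $m\ne n$ is a square and at least three of the $u_m$ lie outside $\cU$. We will prove the following two estimates.

\begin{proposition}\label{flexible}
The number of flexible $\ba\in\Nloc(T)$ for which $X_{\ba}$ contains no good curve is $O_A(T^2L^{-A})$.
\end{proposition}

\begin{proposition}\label{inflexible}
The number of $\ba\in\Nloc(T)$ which are not flexible is at most $T^2L\lambda^{O(1)}$.
\end{proposition}

Together they give Theorem~\ref{selmer}, and then \eqref{upper} follows from Corollary~\ref{gooddense}.

\begin{proof}[Proof of Corollary~\ref{fixed}]
Take $T=U^2\max|b_m|$. By Proposition~\ref{flexible} and Corollary~\ref{gooddense} it suffices to count the tuples in which two of the $u_m$ lie in $\cU$. For any $0<\kappa<1$, \eqref{mean} gives $\#(\cU\cap[1,U])\ll\kappa^{-K}U(\log Y/\log U)^{1-\kappa}$. Now take $\kappa$ small.
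\end{proof}

\subsection{A second moment}
\begin{proof}[Proof of Proposition~\ref{flexible}]
We may assume \eqref{typ} and, after a permutation, that $u_0,u_1,u_2\notin\cU$. Then $\ba$ arises as in \S\ref{tuples} from some $\ba'=(b_mu_m'^2)_m$ and a twisting tuple whose members exceed $Y$. Here it is convenient to write $P_{K+1},P_{K+2}$ for $R_1,R_2$.

Fix $\ba'$, and hence $\Sigma$. Fix also a $\Sigma$-type and powers of two $x_i\in[Y/2,T]$. Let $\mathcal K$ be the set of all $(K+2)$-tuples of primes with $x_i<P_i\le2x_i$. Let $\mathcal E\subset\mathcal K$ be the set of twisting tuples of the given type which give one of the $\ba$ that we are counting. We will show that for every $D>0$
\begin{equation}\label{boxbound}
\#\mathcal E\ll_{A,D}L^{O_A(1)-D}\prod_ix_i ,
\end{equation}
where the exponent $O_A(1)$ does not depend on $D$.

This suffices. If $\mathcal E\ne\emptyset$ then $\#\Sigma\ll_A\lambda$ and $\prod x_i\le T^2/\sqrt{\theta_{\ba'}}$. There are $L^{O_A(1)}$ types and $O(L^{K+2})$ choices for the $x_i$. Moreover $\sum_{\ba'}\theta_{\ba'}^{-1/2}\ll\sum_{N\le T^2}d_{10}(N)/N\ll L^{10}$. So we can take $D$ large in terms of $A$.

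Assume that $\mathcal E\neq\emptyset$ and choose $\bP^0\in\mathcal E$. Put $J:=\lceil L^D\rceil$. We will construct $J$ points $q$ satisfying the hypotheses of Proposition~\ref{core}. Their sets $\cN_1,\dots,\cN_J$ will be pairwise disjoint, and will contain no prime dividing a $D$-exceptional modulus.

Suppose that some of these points have been constructed. Let $\cB$ consist of the primes in the earlier sets $\cN_\nu$, the members of $\bP^0$, and the primes dividing a $D$-exceptional modulus. By Lemma~\ref{exceptional} and \eqref{sizes} below we have $\#\cB=T^{o(1)}$.

The modulus in Lemma~\ref{bulk} is even and $O(T^2)$. Multiply it by a power of two between $T$ and $2T$, and apply Linnik's theorem \cite[Theorem 18.1]{IK} to all invertible classes for this larger modulus. We find that each invertible class for the original modulus contains at least $T$ primes of size $T^{O(1)}$. So we can choose $\Lambda$ as in Lemma~\ref{bulk} among the primes of this size outside $\cB$. We choose $\Pi$ and $\Theta$ among the same primes, in the class of $1$.

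If $p\in\Lambda\cup\Pi\cup\Theta$ has label $j$ then $\Jac{h_j}{p}=1$. Hence $Z$ has primitive points over $\Z_p$ with any given positive value of $v_p(q_j)$. Choose such a point $q^{(p)}$, with valuation $2$ for $p\in\Theta$ and $1$ otherwise. For $p\in\Lambda$ we have $p\equiv3\pmod4$, so after changing the sign of $q_k^{(p)}$ if necessary, $\alpha_j$ is a square modulo $p$.

Now apply Lemma~\ref{sieve} with $M$ the product of the primes in $\Sigma\cup\Lambda\cup\Pi\cup\Theta$ and with $H=T^{O_A(\lambda)}$. This gives the next point $q$. For large $T$ its set $\cN_\nu$ satisfies
\begin{equation}\label{sizes}
\#\cN_\nu\le 2\#\Sigma+7+6K+r\ll_A\lambda,\qquad\prod_{p\in\cN_\nu}p\le H^{3r}\le Q^{1/2}.
\end{equation}

By Proposition~\ref{core} and Lemma~\ref{transport} there are signs $\eta_{i,p}$ with the following property. If a twisting tuple of our type satisfies $\Jac{P_i}{p}=\eta_{i,p}$ for all $i$ and all $p\in\cN_\nu$, then the $\nu$-th point is good for it. Define functions on all of $\mathcal K$ by
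\[
F_\nu(\bP):=\prod_{i=1}^{K+2}\prod_{p\in\cN_\nu}\Big(1+\eta_{i,p}\Jac{P_i}{p}\Big).
\]
Only $O_A(J\lambda Y^{-1}\prod x_i)$ tuples have a member in some $\cN_\nu$, and this is negligible in \eqref{boxbound}. At the other tuples of $\mathcal E$ all the $F_\nu$ vanish. Their number is thus at most
\begin{equation}\label{moment}
\frac1{J^2}\sum_{\bP\in\mathcal K}\Big(\sum_{\nu=1}^J\big(F_\nu(\bP)-1\big)\Big)^2 .
\end{equation}

Put $G:=\max_\nu2^{(K+2)\#\cN_\nu}\le L^{O_A(1)}$. The diagonal terms contribute at most $J^{-1}G^2\prod x_i$ to \eqref{moment}. For $\nu\ne\mu$ the sets $\cN_\nu,\cN_\mu$ are disjoint, so $(F_\nu-1)(F_\mu-1)$ is a sum of at most $G^2$ terms $\pm\prod_i\Jac{P_i}{M_i}$. Here the $M_i$ are squarefree products of primes of $\cN_\nu\cup\cN_\mu$, not all equal to $1$. They are at most $Q$ by \eqref{sizes}, and none of them is $D$-exceptional. The sum of such a term over $\mathcal K$ factorises, and has absolute value at most $L^{-D}\prod x_i$. So \eqref{moment} is at most $2G^2L^{-D}\prod x_i$, which proves \eqref{boxbound}.
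\end{proof}

\subsection{The error terms}
As $b_0b_1b_2b_3$ is a square, each prime divides none, two or all four of the $b_m$. We can thus write uniquely
\[
|b_m|=g\prod_{n\ne m}t_{mn},\qquad t:=\prod t_{mn},
\]
with $gt$ squarefree. Then $\sqrt{b_0b_1b_2b_3}=g^2t$. Let $\sigma_j$ be the sign of $h_j$, so that $h_j$ equals $\sigma_jt_kt_\ell$ up to squares. For an odd prime $p\mid t_j$ the conic $Z$ has a $\Q_p$-point if and only if
\begin{equation}\label{legendre}
\Jac{\sigma_jt_kt_\ell}{p}=1 .
\end{equation}
By Lemma~\ref{geometry} this holds for all $\ba\in\Nloc(T)$.

\begin{proof}[Proof of Proposition~\ref{inflexible}]
Fix the signs of the $b_m$. Suppose first that some $b_mb_n$ is a square, say $b_0b_1$. Then $t_2=t_3=1$ and $\sigma_1=-1$. So by \eqref{legendre} no prime $p\equiv3\pmod4$ divides $t_{01}t_{23}$. Given the $b_m$ there are at most $T^2/(g^2t)$ choices for the $u_m$. Summing over $g,t_{01},t_{23}$ gives $O(T^2L)$.

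In the remaining case we may assume that $u_2,u_3\in\cU$. We distinguish according to whether $\bt$ is degenerate.

Suppose that it is. Then there is a $j$ such that the four $t_{mn}$ which make up $t_kt_\ell$ have no prime factor larger than $Y$. Exactly one of $t_{0j},t_{k\ell}$ has $2$ among its indices. Call it $t_*$. The number of choices for $u_0,u_1,u_3$ is at most $T^{3/2}|b_2|^{1/2}/(g^2t)$. Summing this over $t_*$, subject to $|b_2|\le T/u_2^2$, gives
\[
\ll\frac{T^2}{g^2u_2t'},
\]
where $t'$ is the product of the other five $t_{mn}$. The sum of $1/t'$ is $O(L(\log Y)^4)$. By \eqref{sumU} the total is at most $T^2L\lambda^{O(1)}$.

Now suppose that $\bt$ is non-degenerate. Fix $g,u_2,u_3$ and a box $2^{i_{mn}}\le t_{mn}<2^{i_{mn}+1}$. We have $I(\bt)\geq0$ always, and $I(\bt)=2^{\omega(t^\sharp)}$ under \eqref{legendre}. Apply Lemma~\ref{linked} with the weights $2^{-\omega(t_{mn}^\sharp)}$, and use $I_0\le2$ and \eqref{mean}. The number of $\bt$ in the box which satisfy \eqref{legendre} is then
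\[
\ll\lambda^{12}\prod2^{i_{mn}}(1+i_{mn})^{-1/2}.
\]
Put $\nu_2:=i_{02}+i_{12}+i_{23}$ and $\nu_3:=i_{03}+i_{13}+i_{23}$. Then $2^{\nu_m}\le T/(gu_m^2)$ for $m=2,3$. For each $\bt$ the number of pairs $u_0,u_1$ is at most
\[
\frac{T|b_2b_3|^{1/2}}{g^2t}\ll\frac{T\,2^{(\nu_2+\nu_3)/2}}{gt}.
\]
So the contribution of $g,u_2,u_3$ is
\[
\ll\frac{T\lambda^{12}}{g}\sum_{(i_{mn})}2^{(\nu_2+\nu_3)/2}\prod(1+i_{mn})^{-1/2}.
\]
Fix $\nu_2,\nu_3,i_{01},i_{23}$. The sums over the pairs $i_{02},i_{12}$ and $i_{03},i_{13}$ are bounded, because $\sum_{i+i'=N}(1+i)^{-1/2}(1+i')^{-1/2}\ll1$. The sums over $i_{01}$ and $i_{23}$ are each $O(L^{1/2})$, and those over $\nu_2,\nu_3$ are geometric. We get $O(T^2L\lambda^{12}/(g^2u_2u_3))$, and \eqref{sumU} finishes the proof.
\end{proof}

\subsection{The main term}
\begin{proof}[Proof of \eqref{lower}]
Let $M_0:=16\prod_{3\le p\le31}p$. We consider only the $\ba$ with $g=1$ and signs $(+,+,-,-)$ such that
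\begin{itemize}
\item $t_{mn}=t_{mn}^\sharp\equiv1\pmod{M_0}$, and \eqref{legendre} holds for all $p\mid t$,
\item $x_{mn}<t_{mn}\le2x_{mn}$ for powers of two $x_{mn}\in[T^{1/100},T^{1/50}]$,
\item the $u_m$ are pairwise coprime, coprime to $t$, and congruent to $1$ modulo $M_0$.
\end{itemize}
Over $\R$, and over $\Q_p$ for $p\le31$, the surface is isomorphic to $X_0^4+X_1^4=X_2^4+X_3^4$. If $p\ge37$ and $p\nmid t$ then three coefficients are units. They define a smooth curve of genus $3$, which has a $\Q_p$-point by the Weil bound and Hensel's lemma.

Let $p\mid t_j$. By \eqref{legendre} both $-a_0/a_j$ and $-a_k/a_\ell$ are squares of $p$-adic units. The surface has a $\Q_p$-point if one of them is a fourth power. For $p\equiv3\pmod4$ this always holds. For $p\equiv1\pmod4$ it holds when one of $\Jac{u_0u_j}{p}$, $\Jac{u_ku_\ell}{p}$ takes a prescribed value, so for $\frac34$ of the tuples of invertible classes modulo $p$.

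In a given class modulo $M_0t$, each $u_m\le\sqrt{T/|b_m|}$ takes at least $T^{1/3}$ values. The proportion of the resulting tuples which are not pairwise coprime is at most
\[
6\sum_{37\le p\le\sqrt T}\big(p^{-1}+T^{-1/3}\big)^2\le\tfrac16+o(1).
\]
Also $\prod_{p\mid t}(1-1/p)=1+o(1)$. Let $\omega_1$ count the prime factors congruent to $1$ modulo $4$. Then each $\bt$ gives $\gg(3/4)^{\omega_1(t)}T^2/t$ elements of $\Nloc(T)$.

Put $w(N):=\mu(N)^22^{-\omega(N)}(3/4)^{\omega_1(N)}$. Let $f_{mn}$ be the restriction of $w$ to the $N\in(x_{mn},2x_{mn}]$ with $N=N^\sharp\equiv1\pmod{M_0}$. The mean of $w$ on the primes is $\frac7{16}$, so $\sum_{N\le x}w(N)/N\gg(\log x)^{7/16}$ by \cite[Theorem 1.1]{IK}. Imposing $N=N^\sharp$ loses at most a factor $\prod_{p\le Y}(1+1/p)\ll\lambda^4$. Consider the numbers $N'p$ with $N'\le x_{mn}^{1/3}$ and with $p$ a prime in the appropriate class modulo $M_0$. They show that
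\[
\sum_Nf_{mn}(N)\gg x_{mn}L^{-9/16}\lambda^{-4}.
\]

All our $\bt$ are non-degenerate. Since $t_j\equiv1\pmod4$, quadratic reciprocity gives $I_0(\bt)=2$. Requiring the $t_{mn}$ to be pairwise coprime removes only $O(Y^{-1}\prod x_{mn})$ tuples. So Lemma~\ref{linked} gives, for each box,
\[
\sum_{\bt\text{ satisfying }\eqref{legendre}}(3/4)^{\omega_1(t)}=\sum_{\bt}I(\bt)\prod f_{mn}(t_{mn})\gg L^{-27/8}\lambda^{-24}\prod x_{mn}.
\]
There are $\gg L^6$ boxes, so $\#\Nloc(T)\gg T^2L^{21/8}\lambda^{-24}$.
\end{proof}

This completes the proof of Theorem~\ref{main}.

\section{Surfaces of Picard rank at least two}
If $\theta_{\ba}$ is a square, then the two rulings of the quadric $\sum a_m\xi_m^2=0$ give $\operatorname{rk}\Pic X_{\ba}\ge2$. Corollary~\ref{picard} therefore follows from Theorem~\ref{main} and the next lemma.

\begin{lemma}
There are $O(T^2\log T)$ tuples $\ba$ with $0<|a_m|\le T$ such that $\theta_{\ba}$ is not a square and $\operatorname{rk}\Pic X_{\ba}\geq2$.
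\end{lemma}
\begin{proof}
We use the following facts on the Fermat quartic, see \cite{SSvL}. Its geometric Picard group is generated by the lines, which are defined over $k=\Q(\zeta_8)$. After tensoring with $\mathbb C$, it is the sum of $20$ distinct characters of the diagonal group $\mu_4^4$. These are $(0,0,0,0)$, $(2,2,2,2)$, and the permutations of $(1,3,1,3)$ and $(1,3,2,2)$.

The first two characters span the pull-back of the Picard group of the quadric. If $\theta_{\ba}$ is not a square, then this part has Galois invariants of rank one. So its orthogonal complement contains a non-zero invariant vector. Since $X_{\ba}$ is a diagonal twist of the Fermat quartic, the Galois group of $k$ acts on the $\chi$-eigenline through the quartic Kummer character of $\prod a_m^{\chi_m}$ or its inverse. Hence $\prod a_m^{\chi_m}\in k^{\times4}$ for one of the other $18$ characters $\chi$. As $k$ is unramified away from $2$ and does not contain $\sqrt[4]2$, this means that $\prod|a_m|^{\chi_m}\in\{1,4\}\cdot\Q^{\times4}$. We may assume that all $a_m$ are positive.

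Let $\chi=(1,3,1,3)$. Then $Aa_0a_2=Ba_1a_3$ for coprime $A,B\in\N$, each a fourth power or four times one. There are factorisations $A=A_1A_3$ and $B=B_0B_2$ with $A_m\mid a_m$ and $B_m\mid a_m$. Dividing by these factors leaves an equation $y_0y_2=y_1y_3$ in a box $y_m\le T_m$ with $\prod T_m=T^4/(AB)$. The number of solutions of $y_0y_2=y_0'y_2'$ with $y_m,y_m'\le T_m$ is at most $\sum_{x,x'\le T}T_0T_2/\max(x,x')^2\ll T_0T_2L$, as one sees by writing $y_0/y_0'=x/x'$ in lowest terms. So by Cauchy--Schwarz our equation has $O(T^2L/\sqrt{AB})$ solutions. The sum of $d_2(A)d_2(B)/\sqrt{AB}$ over the possible $A,B$ converges.

Let $\chi=(1,3,2,2)$. Then $a_0=Ny_0^2$ and $a_1=Ny_1^2$ with $y_0,y_1$ coprime, and $y_0y_1a_2a_3$ is a square or twice a square. Write $y_0y_1=sw^2$ with $s$ squarefree. There are at most $T/(sw^2)$ choices for $N$. To count the pairs $a_2,a_3$, sum over the greatest common divisor of their squarefree parts. This gives $O(d_2(s)s^{-1/2}TL)$ pairs. Finally, the sum of $d_2(sw^2)d_2(s)s^{-3/2}w^{-2}$ over $s,w$ converges.
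\end{proof}

\end{document}
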